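\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Exampleintro}{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title{Surfaces with quotient singularities are global quotients}
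\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fulton asked whether a variety with tame quotient singularities is the quotient of a smooth variety by a finite group. We prove that this holds for every surface over an algebraically closed field. It also holds for quasi-projective varieties with isolated singularities up to dimension three in any characteristic, and up to dimension six over the complex numbers. The smooth variety is obtained from the monodromy of a family of subvarieties in a quotient module scheme.
\end{abstract}

\keywords{Quotient singularity, global quotient, quotient scheme, Galois cover, simple singularity, level structure}

\subjclass[2020]{14L30, 14E20, 13A50, 14B05, 14D05}

\maketitle

\section*{Introduction}

Let $K$ be an algebraically closed field and let $X$ be a variety over $K$ with tame quotient singularities. Every complete local ring of $X$ at a closed point is then the invariant ring of a power series ring under a finite group of order invertible in $K$. We call $X$ a \emph{global quotient} if $X \cong Y/\Gamma$ for a smooth variety $Y$ and a finite group $\Gamma$. Fulton asked whether $X$ is always a global quotient, see \cite[Question 1.1]{GS}.

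The following is known.
\begin{enumerate}
\item In characteristic zero, $X$ is the quotient of a smooth scheme by a linear algebraic group \cite[Corollary 2.20]{EHKV}.
\item If $X$ is quasi-projective, then there is a finite surjection from a smooth variety onto $X$ (\cite[Theorem 1]{KV} together with \cite[Theorem 2.18]{EHKV}). This morphism need not be Galois.
\item If $X$ is quasi-projective, the local groups are abelian, and the Weil divisors of $X$ generate the class groups of all complete local rings, then $X$ is a global quotient by an abelian group. This is the theorem of Geraschenko and Satriano \cite[Theorem 1.2]{GS}.
\end{enumerate}
The covers in (3) are made from modules of rank one, and the hypotheses are necessary if $\Gamma$ is to be abelian. They fail for a surface with a singularity of type $D$ or $E$, and even for a factorial surface with a single node. As far as we know, Fulton's question has remained open for surfaces.

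Our starting point is an idea of Brenner \cite{Brenner}. Let a finite group $G$ act on $\A^n$ via $\beta$, and let $\rho$ be a second representation, of dimension $r$. Brenner replaces the module of covariants of $\rho$ by the quotient scheme
\[ Z_\rho = (\A^n \times \A^r)/(\beta \times \rho) \longrightarrow \A^n/\beta \, . \]
This scheme has functions which are not polynomials in the covariants, and its reduced fiber over the vertex is $\A^r/\rho$, see \cite[Sections 5 and 6]{Brenner}. He uses $Z_\rho$ to recover $\rho$ when the cover $\A^n \rightarrow \A^n/\beta$ is given. We use the additional functions to produce a cover.

\begin{Exampleintro}
Let $\operatorname{char} K \neq 2$, and let $G=\Z/(2)$ act on $K[T_1,T_2,W]$ by changing the sign of all variables. The covariants $T_1W$ and $T_2W$ vanish on the fiber of $Z_\rho$ over the singular point of $\A^2/G$. The invariant $W^2$ does not, and the subscheme $W^2=1$ of $Z_\rho$ is the smooth double cover $\A^2 \rightarrow \A^2/G$.

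On a factorial surface with a node, this module of rank one has no global counterpart. The tangent bundle, however, is always available, and at the node it is modelled on $(\A^2 \times \A^2)/G$. There the equations $W_1^2=W_2^2=1$ cut out four points, on which $G$ acts freely. Global equations with these values at the node define a branched cover of the whole surface. What has to be shown is that its Galois closure is smooth.
\end{Exampleintro}

We obtain the following results.
\begin{enumerate}
\item Every surface with tame quotient singularities is a global quotient (Corollary \ref{surfaces}). This settles Fulton's question in dimension two, in every characteristic.
\item Every quasi-projective threefold with isolated tame quotient singularities is a global quotient (Corollary \ref{lowdimension}).
\item Over $\C$, every quasi-projective variety of dimension at most six with isolated quotient singularities is a global quotient (Corollary \ref{lowdimension}).
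\item In any dimension, a quasi-projective variety with isolated tame quotient singularities becomes a global quotient after removing a closed subset which avoids the singular points and has codimension at least four. Over $\C$, one can achieve codimension at least seven (Theorem \ref{main}).
\end{enumerate}
No condition on the local groups or on the class group is needed. We do not decide Fulton's question for nonisolated singularities or in dimension at least seven.

Besides Brenner's quotient schemes, several known ideas enter. Cutting a bundle over an orbifold by general hypersurfaces is the method of Kresch and Vistoli \cite{KV}. The smoothness of the Galois closure of a generic projection of a surface is familiar from the work of Moishezon and Teicher \cite{MT}. Level structures were used by Looijenga \cite{LooijengaPrym} to write the moduli space of stable curves as a global quotient, and for smooth hypersurfaces they are studied in \cite{JL}. The description of the deformations of a simple singularity by its Weyl group is due to Arnold and Brieskorn. Our contribution is to apply these to an arbitrary $X$, by means of a family over $X$ whose fibers over the singular points carry the local groups as automorphism groups.

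In Section \ref{settingsection}, we fix the notation. In Section \ref{tangentsection}, we glue Brenner's quotient schemes by means of the tangent bundle and show that the result has enough functions. Section \ref{datasection} reduces Fulton's question to the existence of certain smooth equivariant covers of spaces of forms, which are independent of $X$. We construct such covers from configurations of points in Section \ref{pointssection} and from hypersurfaces of even dimension in Section \ref{hypersurfacessection}. A reader who is interested only in surfaces and threefolds may skip the latter. The results are put together in Section \ref{globalsection}, and Section \ref{questionssection} contains some questions.

\section{The setting}
\label{settingsection}

Varieties are integral, separated and of finite type over $K$. Points are closed points. The empty set has infinite codimension.

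In Sections \ref{settingsection} to \ref{datasection}, $X$ is a quasi-projective variety of dimension $n \geq 2$ with isolated tame quotient singularities. It is normal. We denote by $\iota: U \rightarrow X$ the inclusion of the regular locus, and we fix a very ample line bundle $L$ on $X$.

Let $x$ be a singular point. We write
\[ \widehat{\OO}_{X,x} = S^{G_x}, \qquad S=K[[T_1, \ldots, T_n]] \, . \]
Since the order of $G_x$ is invertible in $K$, we may assume that the action is given by a faithful linear representation $\beta$. By the theorem of Chevalley, Shephard, Todd and Serre, we may divide by the subgroup generated by the reflections, and so assume that there are none. The same theorem shows that the image of a point of $\A^n$ with nontrivial stabilizer is then singular. As $x$ is an isolated singularity, $G_x$ acts freely on $\A^n \setminus \{0\}$. We set $D= \Spec S$ and let $D^\times$ be the punctured spectrum. Thus $D^\times$ is a $G_x$-torsor over the punctured spectrum of $\widehat{\OO}_{X,x}$.

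We fix an integer $r>n$ and regard $G_x$ as a subgroup of $\GL_r$ via
\[ \rho = \beta \oplus (\text{trivial representation of dimension } r-n) \, . \]
Because of the trivial summand, $G_x$ injects into $\PGL_r$.

For $d,j \geq 1$, let
\[ H_{d,j} = \big( K[W_1, \ldots, W_r]_d \big)^{\oplus j} \]
be the space of $j$-tuples of forms of degree $d$, with its natural action of $\GL_r$. The zero scheme of a tuple $F$ in $\PP^{r-1}$ is denoted by $V(F)$.

If $E$ is a vector bundle of rank $r$ on $U$ and $M$ is a scheme with an action of $\GL_r$, then $M(E) \rightarrow U$ denotes the associated bundle with fiber $M$. It is trivial wherever $E$ is. In particular, $H_{d,j}(E)$ is the vector bundle with sheaf of sections $(\Sym^d E^*)^{\oplus j}$.

\section{The tangent quotient scheme}
\label{tangentsection}

For an integer $a \geq 0$, we consider on $U$ the bundle
\[ E = E_a= (T_U \oplus \OO_U^{r-n}) \otimes L^{-a} \]
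of rank $r$, and on $X$ the graded algebra
\[ \mathcal A = \bigoplus_{d \geq 0} \mathcal A_d, \qquad \mathcal A_d = \iota_* \Sym^d E^* \, . \]
The following lemma says that $\Spec \mathcal A \rightarrow X$ is, formally at each singular point, the quotient scheme $Z_\rho$; compare \cite[Section 18]{Brenner}. We choose once and for all a generator of $L$ at each singular point.

\begin{Lemma}
\label{localmodel}
Let $x$ be a singular point. The pull-back of $E$ to $D^\times$ is $G_x$-equivariantly isomorphic to $D^\times \times \A^r$ with the action $\beta \times \rho$. The sheaves $\mathcal A_d$ are coherent, and
\[ \mathcal A_d \otimes \widehat{\OO}_{X,x} = \big( S[W_1, \ldots, W_r]_d \big)^{G_x} \, . \]
\end{Lemma}
\begin{proof}
The natural map $\Omega_{X,x} \otimes S \rightarrow \bigoplus_i S \, dT_i$ is equivariant. It is surjective over $D^\times$, because $S^{G_x} \subseteq S$ is unramified there. Both sides are locally free of rank $n$ on $D^\times$, so it is an isomorphism over $D^\times$. This gives the first statement.

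The direct image under $\iota$ of a vector bundle is coherent, since $X$ is normal and $X \setminus U$ has codimension at least two. Its formation commutes with the flat base change to $\widehat{\OO}_{X,x}$. Hence the left-hand side consists of the invariant sections of $\Sym^d E^*$ over $D^\times$, and $\Gamma(D^\times, \OO)=S$.
\end{proof}

Let $H=H_{d,j}$. By Lemma \ref{localmodel}, a section $s$ of $H(E)$ over $U$ determines at each singular point $x$ a $G_x$-equivariant morphism
\[ s_x : D \longrightarrow H \, . \]
We call $s(x)=s_x(0) \in H^{G_x}$ the \emph{value} of $s$ at $x$.

\begin{Lemma}
\label{enoughsections}
Let $H=H_{d,j}$. For $a$ sufficiently large, there is a finite-dimensional space $\Lambda$ of sections of $H(E)$ over $U$ with the following properties.
\begin{enumerate}
\item For every $u \in U$, the map $\Lambda \rightarrow H(E) \otimes \OO_u/\m_u^2$ is surjective.
\item For every singular point $x$, the map $\Lambda \rightarrow H^{G_x}$, $s \mapsto s(x)$, is surjective.
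\end{enumerate}
\end{Lemma}
\begin{proof}
Set $\mathcal F= \iota_* H(E_0)$, so that $\iota_* H(E_a)= \mathcal F \otimes L^{ad}$. For large $a$, the sheaf $\mathcal F \otimes L^{ad-1}$ is generated by a finite-dimensional space $\Lambda_1$ of global sections. Let $\Lambda_2 \subseteq \Gamma(X,L)$ be a finite-dimensional space which embeds $X$, and let $\Lambda$ be spanned by the products of elements of $\Lambda_1$ and $\Lambda_2$. Property (1) holds because $\Lambda_2$ maps onto $L \otimes \OO_u/\m_u^2$.

The space $\Lambda$ generates $\mathcal F \otimes L^{ad}$, so it maps onto $(S \otimes H)^{G_x}/\m_x (S \otimes H)^{G_x}$. Evaluation at $0$ factors through this quotient. It is onto $H^{G_x}$, since $1 \otimes F$ is invariant for $F \in H^{G_x}$. This proves (2).
\end{proof}

\begin{Remark}
\label{covariantsfail}
For (2), it is essential to work with the invariant algebra $\mathcal A$ and not with the symmetric algebra of the module of covariants $\mathcal A_1$. The value at $x$ of a covariant is an invariant linear form, so it involves only $W_{n+1}, \ldots, W_r$. The same holds for every polynomial in the covariants. The zero scheme of such forms is a cone with vertex $\PP^{n-1}$, and they are of no use for what follows.
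\end{Remark}

\section{Covering data}
\label{datasection}

We now isolate what is needed in order to turn a section of $H(E)$ into a smooth Galois cover of $X$.

\begin{Definition}
\label{datum}
A \emph{covering datum} on $H=H_{d,j}$ consists of nonempty $\GL_r$-stable open subsets $H' \subseteq H^\circ \subseteq H$, a finite group $\Gamma$, and a finite morphism
\[ \pi: \widetilde H \longrightarrow H^\circ \]
such that the following conditions hold.
\begin{enumerate}
\item The scheme $\widetilde H$ is smooth of pure dimension $\dim H$. It carries commuting actions of $\GL_r$ and $\Gamma$, and $\pi$ is $\GL_r$-equivariant and $\Gamma$-invariant.
\item Over $H'$, the morphism $\pi$ is a $\Gamma$-torsor.
\item For each $c \geq 1$, the points $y \in \widetilde H$ with $\dim \coker d\pi_y \geq c$ form a subset of codimension at least $c$.
\end{enumerate}
The \emph{range} of the datum is the codimension of $H \setminus H^\circ$ in $H$. We say that the datum \emph{detects} a finite subgroup $G \subseteq \GL_r$ if there is an $F \in H' \cap H^G$ such that $G$ acts freely on $\pi^{-1}(F)$.
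\end{Definition}

We do not require $\widetilde H$ to be connected. By (1), the morphism $\pi$ is flat.

\begin{Remark}
\label{characteristiczero}
In characteristic zero, condition (3) is automatic. Let $C$ be an irreducible component of the subset in question. The finite morphism $\pi|_C$ is an immersion on tangent spaces at a general point $y$ of $C$. Hence $\dim C \leq \operatorname{rank} d\pi_y \leq \dim H-c$.
\end{Remark}

\begin{Lemma}
\label{detectall}
If a covering datum detects $G$, then $G$ acts freely on $\pi^{-1}(F)$ for every $F \in H' \cap H^G$.
\end{Lemma}
\begin{proof}
The set $H' \cap H^G$ is open in a vector space, hence connected. An element $g \in G$ acts on its preimage, which is a finite \'etale cover of it, as an automorphism over the base. The fixed locus of $g$ is therefore open and closed, and so is its image in $H' \cap H^G$. For $g \neq 1$, this image misses a point, so it is empty.
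\end{proof}

For the rest of this section, we fix a covering datum on $H$, and we choose $a$ and $\Lambda$ as in Lemma \ref{enoughsections}. For $s \in \Lambda$, we set
\[ B_s= \{ u \in U \mid s(u) \notin H^\circ(E) \} \]
and
\[ Y_s = (U \setminus B_s) \times_{H^\circ(E)} \widetilde H(E) \, , \]
where the fiber product is formed by means of $s$. The scheme $Y_s$ is finite and flat over $U \setminus B_s$, and $\Gamma$ acts on it.

\begin{Lemma}
\label{bertini}
For general $s \in \Lambda$, the codimension of $B_s$ is at least the range of the datum, and $Y_s$ is smooth.
\end{Lemma}
\begin{proof}
Let $b$ be the range and set $h= \dim H$. Since $\Lambda$ maps onto every fiber of $H(E)$, the pairs $(s,u)$ with $u \in B_s$ form a set of dimension at most $\dim \Lambda + n-b$. This gives the first statement.

Let $y \in \widetilde H(E)$ lie over $u \in U$. We trivialize $E$ near $u$, so that sections become morphisms to $H$, and we set $c= \dim \coker d\pi_y$. If $s(u)=\pi(y)$, then $Y_s$ is smooth at $y$ provided that the composition
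\begin{equation}
\label{transversal}
T_uU \stackrel{ds}{\longrightarrow} H \longrightarrow \coker d\pi_y
\end{equation}
is surjective. There is nothing to check for $c=0$.

Fix $c \geq 1$. By Definition \ref{datum} (3), the points $y \in \widetilde H(E)$ with this value of $c$ form a set of dimension at most $n+h-c$. By Lemma \ref{enoughsections} (1), the equation $s(u)=\pi(y)$ imposes $h$ conditions on $s$, and subject to these, every linear map occurs in (\ref{transversal}). For $c \leq n$, the nonsurjective maps have codimension $n-c+1$. Hence the pairs $(s,y)$ with $s(u)=\pi(y)$ for which (\ref{transversal}) is not surjective form a set of dimension at most
\[ (n+h-c) + \dim \Lambda - h - (n-c+1) = \dim \Lambda -1 \, . \]
For $c>n$, all pairs with $s(u)=\pi(y)$ form a set of dimension at most $\dim \Lambda+n-c < \dim \Lambda$. So a general $s$ occurs in none of these pairs.
\end{proof}

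\begin{Lemma}
\label{localcover}
Let $x$ be a singular point, suppose that the datum detects $G=G_x$, and suppose that $F=s(x)$ lies in $H'$. Then $s$ takes values in $H'(E)$ on a punctured neighborhood of $x$. The restriction of $Y_s$ to the punctured spectrum of $\widehat{\OO}_{X,x}$ is a disjoint union of copies of $D^\times$, indexed by the $G$-orbits in $\pi^{-1}(F)$.
\end{Lemma}
\begin{proof}
Since $H'$ is open and $D$ is local, we have $s_x(D) \subseteq H'$. The image of $D^\times$ in $X$ consists of all proper generizations of $x$. Hence $x$ is not in the closure of the set where $s$ leaves $H'(E)$.

The scheme $D \times_{H} \widetilde H$, formed by means of $s_x$, is finite and \'etale over $D$. As $S$ is complete with residue field $K$, each point of $\pi^{-1}(F)$ lies on exactly one section, and
\[ D \times_H \widetilde H = D \times \pi^{-1}(F) \, . \]
By the uniqueness of the sections, this identification is equivariant for the diagonal actions of $G$. By Lemma \ref{localmodel}, the pull-back of $Y_s$ to $D^\times$ is therefore $D^\times \times \pi^{-1}(F)$ with the diagonal action. The restriction of $Y_s$ to $D^\times/G$ is the quotient
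\[ \big( D^\times \times \pi^{-1}(F) \big)/G \, . \]
By Lemma \ref{detectall}, $G$ acts freely on the finite set $\pi^{-1}(F)$. So each orbit contributes one copy of $D^\times$.
\end{proof}

\begin{Theorem}
\label{criterion}
Suppose that there is a covering datum of range at least $b$ which detects $G_x$ for every singular point $x$ of $X$. Then there is a closed subset $B \subseteq X$ of codimension at least $b$, disjoint from the singular locus, such that $X \setminus B$ is a global quotient.
\end{Theorem}
\begin{proof}
We may assume that $X$ is singular. By Lemma \ref{enoughsections} (2), a general $s \in \Lambda$ satisfies $s(x) \in H'$ for each of the finitely many singular points $x$. We choose such an $s$ for which Lemma \ref{bertini} also holds, and we set $B=B_s$. By Lemma \ref{localcover}, $B$ is closed in $X$, and $Y_s$ is a $\Gamma$-torsor over a nonempty open subset of $U$. By flatness, every component of $Y_s$ dominates $U$.

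Let $Y$ be the normalization of $X \setminus B$ in the total ring of fractions of $Y_s$. It is finite over $X \setminus B$, and the action of $\Gamma$ extends to it. Over $U \setminus B$, it coincides with the smooth scheme $Y_s$. Let $x$ be a singular point. Since $X$ is excellent, $Y \times_X \Spec \widehat{\OO}_{X,x}$ is normal. It is thus the normalization of $\Spec \widehat{\OO}_{X,x}$ in the cover described in Lemma \ref{localcover}, that is, a disjoint union of copies of $D$. Hence $Y$ is smooth everywhere.

The group $\Gamma$ permutes the components of $Y$ transitively. Let $Y_0$ be one of them and let $\Gamma_0$ be its stabilizer. Then $Y_0$ is a smooth variety, and the morphism $Y_0/\Gamma_0 \rightarrow X \setminus B$ is finite and birational. It is an isomorphism, because $X$ is normal.
\end{proof}

\begin{Remark}
\label{stabilizers}
The proof shows that the quotient map is \'etale over a punctured neighborhood of each singular point $x$, and that the stabilizers of the points above $x$ are isomorphic to $G_x$.
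\end{Remark}

\section{Points}
\label{pointssection}

In this section, $K$ has arbitrary characteristic. We set $m=r-1$ and $H=H_{d,m}$ with $d \geq 7$. So a general $F \in H$ defines a set of $e=d^m$ points in $\PP^m$, and our cover will consist of the orderings of these points.

A finite scheme is \emph{curvilinear} if its local rings have the form $K[t]/(t^{k_i})$. We call $\sum_i (k_i-1)$ its \emph{excess}. We will use that the forms of degree $d$ map onto the sections of $\OO(d)$ on any finite subscheme of $\PP^m$ of length at most $d+1$.

\begin{Lemma}
\label{pointscodimension}
The following hold.
\begin{enumerate}
\item The $F \in H$ for which $V(F)$ has a tangent space of dimension at least two form a subset of codimension at least $4$.
\item For $1 \leq c \leq 4$, the $F \in H$ for which $V(F)$ contains a curvilinear subscheme of excess $c$ form a subset of codimension at least $c$.
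\end{enumerate}
\end{Lemma}
\begin{proof}
(1) At a given point, the values and the first derivatives of $F$ are arbitrary. Vanishing at the point imposes $m$ conditions, and the $m \times m$ matrices of corank at least two have codimension $4$. The point moves in dimension $m$.

(2) We may discard the reduced points of the subscheme. Then all $k_i \geq 2$, and the length is at most $2c \leq 8$. Containing a given such subscheme therefore imposes $m \sum_i k_i$ conditions on $F$.

A curvilinear scheme of length $k$ supported at a given point is, after renumbering affine coordinates centered at that point, given by $t_1^k=0$ and $t_l= \varphi_l(t_1)$ for $2 \leq l \leq m$. Here the $\varphi_l$ are polynomials of degree less than $k$ without constant term. So these schemes depend on $(k-1)(m-1)$ parameters. The codimension is at least
\[ \sum_i \big( mk_i - m - (k_i-1)(m-1) \big) = \sum_i (k_i-1)=c \, . \qedhere \]
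\end{proof}

Let $H^\circ$ be the complement of the closure of the two subsets given by (1) and by (2) with $c=4$. A scheme of positive dimension contains a curvilinear scheme of length five. Hence, for $F \in H^\circ$, the scheme $V(F)$ is finite and curvilinear of excess at most three.

Let $H'$ be the open subset where $V(F)$ is finite and reduced. It is nonempty by the theorem of Bertini, and it is contained in $H^\circ$. The universal zero scheme is finite and flat of degree $e$ over $H^\circ$, since its fibers are complete intersections, and it is \'etale over $H'$. The orderings of the points of $V(F)$ form a torsor over $H'$ under the symmetric group $\Gamma=S_e$. We let $\pi: \widetilde H \rightarrow H^\circ$ be the normalization of $H^\circ$ in this torsor. The commuting actions of $\GL_r$ and $\Gamma$ on the torsor extend to $\widetilde H$.

\begin{Lemma}
\label{pointsdatum}
This is a covering datum of range at least $4$.
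\end{Lemma}
\begin{proof}
The range is given by Lemma \ref{pointscodimension}. Let $F \in H^\circ$ and set $R= \widehat{\OO}_{H,F}$. Over $R$, the universal zero scheme is a disjoint union of finite free $R$-schemes, one for each point $p$ of $V(F)$. The reduced points give sections. Let $p$ be a nonreduced point, of length $k=k_p$, and choose an affine coordinate $t$ which vanishes at $p$ and generates the local ring of $V(F)$. By the lemma of Nakayama, the corresponding $R$-algebra is
\[ R[t]/(t^k+a_{p,1}t^{k-1} + \cdots + a_{p,k}) \]
with $a_{p,i} \in \m_R$.

We claim that the $a_{p,i}$, for all nonreduced $p$ and all $i$, are part of a regular system of parameters of $R$. Let $V_0$ be the union of the nonreduced components of $V(F)$ and let $I$ be its ideal sheaf. Its length is at most six. After trivializing $\OO(d)$ near $V_0$, the $m$ entries of $F$ form a basis of $I/I^2$. The map
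\[ H = T_FH \longrightarrow \Hom(I/I^2, \OO_{V_0}) \cong \OO_{V_0}^{\, m} \, , \]
which assigns to a tangent vector the induced first order deformation of $V_0$, is then, up to sign, the restriction of forms to $V_0$. So it is surjective. Near $p$, the scheme $V_0$ is given by $t^k=0$ and by equations expressing the other coordinates as polynomials in $t$. Deforming only the first equation gives a first order deformation with any prescribed values of the $a_{p,i}$. Hence the differentials of the $a_{p,i}$ are linearly independent, which proves the claim.

We write $R=K[[a_{p,i},z_l]]$ and consider the finite extension
\[ R \subseteq R'=K[[t_{p,i},z_l]] \]
defined by
\[ t^{k}+a_{p,1}t^{k-1}+ \cdots + a_{p,k} = \prod_{i=1}^{k} (t-t_{p,i}) \, . \]
Over $H'$, the scheme $\Spec R'$ parametrizes the orderings of the roots of each of these polynomials. The torsor of all orderings is a disjoint union of copies of it. Since $R'$ is normal, $\widetilde H \times_H \Spec R$ is a disjoint union of copies of $\Spec R'$. Thus $\widetilde H$ is smooth of pure dimension $\dim H$.

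Finally, $a_{p,i}$ is a form of degree $i$ in the $t_{p,1}, \ldots, t_{p,k}$, and $a_{p,1} \neq 0$. So the cokernel of $d\pi$ at a point above $F$ has dimension $\sum_p (k_p-1)$, which is the excess of $V(F)$. Condition (3) of Definition \ref{datum} now follows from Lemma \ref{pointscodimension} (2).
\end{proof}

\begin{Lemma}
\label{pointsdetect}
Let $G \subseteq \GL_r$ be a finite subgroup which injects into $\PGL_r$. If $d$ is sufficiently divisible, then this covering datum detects $G$.
\end{Lemma}
\begin{proof}
For $d$ sufficiently divisible, the invariant forms of degree $d$ generate the $d$th Veronese subring of $K[W_1, \ldots, W_r]^G$. So they embed $\PP^m/G$ into a projective space. Since $G$ acts faithfully on $\PP^m$, the quotient map is a $G$-torsor over a dense open subset, and this subset is smooth. By the theorem of Bertini, a general linear section of $\PP^m/G$ of codimension $m$ is a reduced finite subscheme of that open subset. Its preimage is $V(F)$ for some $F \in H^G$. Hence $F \in H'$, and $G$ acts freely on $V(F)$. It then acts freely on the set of orderings.
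\end{proof}

\section{Hypersurfaces}
\label{hypersurfacessection}

In this section, $K=\C$. We assume that $r \geq 4$ is even, and we take $H=H_{d,1}$ with $d \geq 55$ and $d>r$. We set $m=r-1$. For $F \neq 0$, the scheme $V(F) \subseteq \PP^m$ is a hypersurface of even dimension $N=r-2$. The symmetric groups of the previous section will be replaced by Weyl groups, and the orderings by level structures.

We need two facts on simple hypersurface singularities. The first is the beginning of Arnold's classification, see \cite{Arnold} and \cite[Volume I, Part II]{AGV}.
\begin{enumerate}
\item[(A)] Let $J$ be the space of $7$-jets of functions on $(\C^m,0)$. The jets which define a singularity of one of the types
\[ A_1, \ldots, A_6,\ D_4,\ D_5,\ D_6,\ E_6 \]
form subsets of codimension $m+\mu$ in $J$, where the index $\mu$ is the Milnor number. These singularities are determined by their $7$-jets. All other singular jets lie in a subset of codimension $m+7$.
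\end{enumerate}
To recall how the last number arises, the singular jets have codimension $m+1$. Among them, the jets with Hessian of corank one, two and at least three have codimension $1$, $3$ and $6$. In corank one, the types $A_2, \ldots, A_6$ leave a remainder of codimension $6$. In corank two, the same is true of $D_4$, $D_5$, $D_6$ and $E_6$.

The second fact is due to Arnold and Brieskorn, see \cite{Arnold}, \cite{Brieskorn}, \cite[Volume II, Chapter 3]{AGV} and \cite{LooijengaICIS}.
\begin{enumerate}
\item[(B)] Consider a simple hypersurface singularity of even dimension. Let $Q$ be the root lattice of the same type, $\mathfrak h=Q \otimes \C$, and $W$ the Weyl group. The base of the miniversal deformation is the germ of $\mathfrak h/W$ at the origin, and the discriminant is the image of the mirrors. The middle homology of the Milnor fiber is $Q$, up to the sign of the intersection form. The monodromy representation on it is the natural surjection from the fundamental group of the complement of the discriminant onto $W$, defined by the cover $\mathfrak h \rightarrow \mathfrak h/W$.
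\end{enumerate}

We also use the lemma of Minkowski, which says that a finite subgroup of $\GL_b(\Z)$ injects into $\GL_b(\F_3)$.

We call $F \in H$ \emph{good} if all singular points of $V(F)$ have one of the types listed in (A) and the sum of their Milnor numbers is at most six.

\begin{Lemma}
\label{hypersurfacescodimension}
The forms which are not good lie in a closed $\GL_r$-stable subset of codimension at least $7$ which contains no form with $V(F)$ smooth.
\end{Lemma}
\begin{proof}
The $7$-jets of a form of degree $d \geq 55$ at up to seven distinct points can be prescribed independently. Indeed, a product of eighth powers of six linear forms has vanishing $7$-jets at six of the points and is a unit at the remaining one, and we can multiply it by any form of degree $d-48 \geq 7$.

By (A), the forms with a singular point not in the list have codimension at least $(m+7)-m=7$. Any other form which is not good has $k \leq 7$ singular points from the list with $\mu_1+ \cdots + \mu_k \geq 7$. For fixed $k$ and fixed types, such forms have codimension at least
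\[ \sum_{i=1}^k (m+\mu_i) - km \geq 7 \, . \]
Finitely many choices of $k$ and of the types suffice. We take the closure of the set of forms which are not good. It lies in the discriminant, which is closed.
\end{proof}

Let $H^\circ$ be the complement of this closed subset, and let $H' \subseteq H^\circ$ be the set of forms defining smooth hypersurfaces. The integral cohomology of a smooth hypersurface is torsion free. Hence the groups
\[ H^N(V(F), \F_3) = H^N(V(F),\Z) \otimes \F_3 \]
form a local system on $H'$, say of rank $b$. Its bases form a finite \'etale torsor over $H'$ under $\Gamma= \GL_b(\F_3)$. The group $\GL_r$ acts on the universal hypersurface and therefore on this torsor, commuting with $\Gamma$. We let $\pi: \widetilde H \rightarrow H^\circ$ be the normalization of $H^\circ$ in the torsor. Both actions extend to $\widetilde H$.

\begin{Lemma}
\label{hypersurfacesdatum}
This is a covering datum of range at least $7$.
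\end{Lemma}
\begin{proof}
By Lemma \ref{hypersurfacescodimension} and Remark \ref{characteristiczero}, we only have to show that $\widetilde H$ is smooth. This can be checked in the analytic topology.

Let $F \in H^\circ$. For a singular point $p$ of $V(F)$, let $Q_p$, $\mathfrak h_p$ and $W_p$ be as in (B). The universal hypersurface induces a map of germs
\[ (H,F) \longrightarrow \prod_p (\mathfrak h_p/W_p,0) \, . \]
Its differential is the natural map from $H$ to the direct sum of the Tjurina algebras. There are at most six singular points, and each Tjurina algebra has length at most six, so it is a quotient of the algebra of $7$-jets. By the first paragraph of the proof of Lemma \ref{hypersurfacescodimension}, the differential is surjective. Hence $F$ has a neighborhood of the form
\[ \Omega = \Omega_0 \times \prod_p \Omega_p/W_p \, , \]
where $\Omega_0$ is a ball and $\Omega_p$ is a $W_p$-invariant ball around $0$ in $\mathfrak h_p$. If $\Omega$ is small, then the hypersurfaces in $\Omega$ are smooth outside the Milnor balls around the points $p$. So $\Omega' = \Omega \cap H'$ is the complement of the images of the mirrors. Set $W= \prod_p W_p$. The smooth space
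\[ \widetilde \Omega= \Omega_0 \times \prod_p \Omega_p \]
is finite over $\Omega$, and over $\Omega'$ it is the connected cover belonging to the natural surjection $\pi_1(\Omega') \rightarrow W$.

We compute the monodromy at a base point $F' \in \Omega'$. The Milnor fibers are disjoint, so the map
\[ Q= \bigoplus_p Q_p \longrightarrow H_N(V(F'),\Z) \cong H^N(V(F'),\Z) \]
respects the intersection forms. The form on $Q$ is definite. Therefore the map is injective, and
\[ H^N(V(F'),\Q) = (Q \otimes \Q) \oplus Q^\perp \, . \]
The group $\pi_1(\Omega')$ is generated by meridians of the discriminant. These act by Picard--Lefschetz transformations in vanishing cycles which lie in $Q$, and so they act trivially on $Q^\perp$. By (B), the action on $Q$ is the natural faithful action of $W$. Thus the monodromy on $H^N(V(F'),\Z)$ has the same kernel as $\pi_1(\Omega') \rightarrow W$. Its image is finite, so by the lemma of Minkowski, the monodromy on $H^N(V(F'),\F_3)$ has this kernel as well.

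It follows that every connected component of $\pi^{-1}(\Omega')$ is isomorphic over $\Omega'$ to the restriction of $\widetilde \Omega$. A normal finite cover of $\Omega$ is determined by its restriction to $\Omega'$. Hence $\pi^{-1}(\Omega)$ is a disjoint union of copies of $\widetilde \Omega$, and it is smooth.
\end{proof}

\begin{Lemma}
\label{hypersurfacesdetect}
Let $G \subseteq \GL_r$ be a finite subgroup which injects into $\PGL_r$. If the order of $G$ divides $d$, then this covering datum detects $G$.
\end{Lemma}
\begin{proof}
Given a point of $\PP^m$, choose a linear form which vanishes nowhere on its orbit. A power of the product of its $G$-translates is an invariant form of degree $d$ which does not vanish at the point. So the invariant forms of degree $d$ have no base point. By the theorem of Bertini, there is an $F \in H^G$ with $V(F)$ smooth.

Suppose that $g \in G$ acts trivially on $H^N(V(F),\Z)$. Then it acts trivially on the holomorphic $N$-forms. The canonical bundle of $V(F)$ is $\OO(d-r)$, which is very ample, so $g$ is the identity on $V(F)$. As $V(F)$ is irreducible and lies in no hyperplane, $g$ is a scalar, and hence $g=1$. By the lemma of Minkowski, $G$ acts faithfully on $H^N(V(F),\F_3)$. Therefore it acts freely on the set of bases, which is $\pi^{-1}(F)$.
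\end{proof}

\begin{Remark}
\label{seven}
The bound $7$ comes from the singular points with Hessian of corank three. The general one is a simple elliptic singularity of type $\widetilde E_6$. Its monodromy group is infinite, and the proof of Lemma \ref{hypersurfacesdatum} does not apply to it. The parity of $N$ matters for a similar reason, since in odd dimension the Picard--Lefschetz transformations are transvections.
\end{Remark}

\section{Global quotients}
\label{globalsection}

We combine the criterion of Section \ref{datasection} with the two constructions.

\begin{Theorem}
\label{main}
Let $X$ be a quasi-projective variety with isolated tame quotient singularities over an algebraically closed field $K$. Then there is a closed subset $B \subseteq X$ of codimension at least $4$, disjoint from the singular locus, such that $X \setminus B$ is the quotient of a smooth variety by a finite group. If $K=\C$, then $B$ can be chosen of codimension at least $7$.
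\end{Theorem}
\begin{proof}
We may assume that $X$ is singular, so that $n \geq 2$. For every $r>n$, the finitely many groups $G_x \subseteq \GL_r$ inject into $\PGL_r$.

For the first statement, take $r=n+1$ and a degree $d \geq 7$ which is sufficiently divisible for all $G_x$. Lemma \ref{pointsdatum} and Lemma \ref{pointsdetect} give a covering datum of range at least $4$ which detects all $G_x$.

For the second statement, take an even $r>n$ and a degree $d> \max(55,r)$ which is divisible by the orders of all $G_x$. Lemma \ref{hypersurfacesdatum} and Lemma \ref{hypersurfacesdetect} give a covering datum of range at least $7$ which detects all $G_x$.

In both cases, Theorem \ref{criterion} gives the result.
\end{proof}

\begin{Corollary}
\label{lowdimension}
Let $X$ be a quasi-projective variety with isolated tame quotient singularities. Suppose that $\dim X \leq 3$, or that $K=\C$ and $\dim X \leq 6$. Then $X \cong Y/\Gamma$ with a smooth quasi-projective variety $Y$ and a finite group $\Gamma$. If $X$ is projective, then so is $Y$.
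\end{Corollary}
\begin{proof}
The set $B$ in Theorem \ref{main} is empty, and $Y$ is finite over $X$.
\end{proof}

For surfaces, quasi-projectivity is automatic. This is well known, and we include the argument for completeness.

\begin{Lemma}
\label{quasiprojective}
A surface $X$ with tame quotient singularities is quasi-projective.
\end{Lemma}
\begin{proof}
We embed $X$ into a complete normal surface by the theorem of Nagata, and we resolve the singular points outside $X$, see \cite{Lipman}. So we may assume that $X$ is complete. The class group of $\OO_{X,x}$ injects into that of its completion, which is annihilated by the order of $G_x$. Hence every Weil divisor on $X$ is $\Q$-Cartier.

Let $g: \widetilde X \rightarrow X$ be a resolution. A smooth complete surface is projective, so there is an effective ample divisor $A$ on $\widetilde X$ without exceptional components. We have $g^*g_*A=A+\Theta$ with an effective exceptional $\Q$-divisor $\Theta$. For a curve $C \subseteq X$ with strict transform $\widetilde C$, we get
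\[ g_*A \cdot C = (A+\Theta) \cdot \widetilde C>0 \, . \]
Since $g_*A$ is effective and nonzero, this also gives $(g_*A)^2>0$. By the criterion of Nakai and Moishezon, $g_*A$ is ample.
\end{proof}

\begin{Corollary}
\label{surfaces}
Every surface with tame quotient singularities over an algebraically closed field is the quotient of a smooth surface by a finite group.
\end{Corollary}
\begin{proof}
The surface is normal, so its singularities are isolated. The result follows from Lemma \ref{quasiprojective} and Corollary \ref{lowdimension}.
\end{proof}

\begin{Remark}
For a surface, a general section avoids the tuples of excess three, by Lemma \ref{pointscodimension} (2). The local description in the proof of Lemma \ref{pointsdatum} then shows that the stabilizers above the regular points of $X$ are trivial or isomorphic to $S_2$, $S_2 \times S_2$ or $S_3$. Above a singular point $x$, the stabilizer is $G_x$ by Remark \ref{stabilizers}. Only the singularities are assumed to be tame. In positive characteristic, the order of $\Gamma$ may be divisible by the characteristic.
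\end{Remark}

\section{Questions}
\label{questionssection}

The construction leaves the following points open.

\begin{Question}
Is every complex projective variety of dimension at least seven with isolated quotient singularities a global quotient? By Theorem \ref{criterion}, it would suffice to find covering data of arbitrarily large range which detect the local groups. Remark \ref{seven} shows where our argument stops.
\end{Question}

\begin{Question}
Does Corollary \ref{lowdimension} hold in dimensions four, five and six in positive characteristic?
\end{Question}

\begin{Question}
For a surface with tame quotient singularities in characteristic $p$, can $\Gamma$ be chosen of order prime to $p$?
\end{Question}

\end{document}
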